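# Joint law of distant level spacings to all orders beyond the Dyson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyson's conjecture concerns one number attached to two level spacings $k$ levels apart, their covariance. We determine the asymptotics of their whole joint law. For the $\mathrm{Sine}_\beta$ process with any $\beta>0$, the joint law of two blocks of consecutive spacings has a complete asymptotic expansion in total variation, in powers of $1/k$ and $\log k$. The highest logarithm at every even order is found explicitly and involves only the response of a single block to dilations. For any measurable function of a block with polynomial growth, the autocovariance contains only even powers of $1/k$. The proof uses the conserved charges and a boost operator of the Sutherland model.

***Introduction.***—Let $\dots<x_0<x_1<\dots$ be the levels of the $\mathrm{Sine}_\beta$ process [1,2] of unit density, seen from a typical level. The spacings $s_j=x_j-x_{j-1}$ form a stationary sequence, whose average we denote by $\langle\cdot\rangle$. According to Dyson's conjecture [3,4], the autocovariance $\delta I_k=\mathrm{cov}(s_0,s_k)$ behaves as $-1/\beta\pi^2k^2$. For $\beta=2$, Riser, Tian and Kanzieper [5] used a Painlevé representation of the power spectrum to obtain

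$$\delta I_k=-\frac1{2\pi^2k^2}-\frac{3}{2\pi^4k^4}\Big(\log(2\pi k)+\gamma-\frac{11}6\Big)+o(k^{-4}).\tag{1}$$

Their sequel [6] treats the variance of an ordered level for $\beta=2$ and states conjectures for $\beta=1,4$.

***From autocovariances to the joint law.***—The quantity $\delta I_k$ is special. It is half the second difference of $\mathrm{var}(x_k-x_0)$, so it is determined by the number of levels in a single interval, on which much is known for all $\beta$ (see [7]). No such reduction is available for a nonlinear function of spacings, such as the spacing ratio [8].

For such functions, the results we know of are upper bounds. Erdős and Yau [9] proved a weak power-law decay of correlations in local log-gases. Covariance bounds for functions of GUE gaps were obtained in [10] and applied in [11]. Boursier [12] found the sharp exponent for Riesz gases, a family whose endpoint, the log-gas, is not covered. The recent results [13,14] on $\mathrm{Sine}_\beta$ concern levels at a prescribed distance, rather than a prescribed number of levels apart.

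***Motivation.***—We ask whether the structure seen in Eq. (1) belongs to the joint law of the spacings, whether it persists to all orders, and whether it survives without determinantal formulas. All three answers are positive.

***Main results and discussion.***—Fix $\beta>0$ and $m\ge1$. Let $\mathbf s_k=(s_{k+1},\dots,s_{k+m})$, let $P$ be its law, and let $P_k$ be the law of $(\mathbf s_0,\mathbf s_k)$. For a signed measure $\mu$, put $\|\mu\|_{[p]}=\int(1+|\mathbf s|+|\mathbf s'|)^p\,d|\mu|$.

Our *first main result* is that there are signed measures $\mu_{a,b}$ on $(0,\infty)^{2m}$, with all these norms finite, such that for every integer $A\ge2$ and every $p\ge0$,

$$\Big\|P_k-P\otimes P-\sum_{a=2}^{A-1}\ \sum_{0\le b\le a/2-1}\mu_{a,b}\frac{\log^bk}{k^a}\Big\|_{[p]}=O\Big(\frac{\log^{\lfloor A/2\rfloor-1}k}{k^A}\Big).\tag{2}$$

Put $\sigma^2=2/\beta\pi^2$ and $\dot P(f)=\frac{d}{dt}\langle f(t\mathbf s_0)\rangle|_{t=1}$, and let $\top$ denote the exchange of the two blocks. Our *second main result* is that the distribution $\dot P$ is a signed measure with finite moments, and that

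$$\mu_{2j,j-1}=-\tfrac12(2j-1)!!\,\sigma^{2j}\,\dot P\otimes\dot P,\qquad \mu_{a,b}^{\top}=(-1)^a\mu_{a,b}.\tag{3}$$

In particular, Dyson's law holds for all measurable $f_1,f_2$ of polynomial growth:

$$\mathrm{cov}\big(f_1(\mathbf s_0),f_2(\mathbf s_k)\big)=-\frac{\dot P(f_1)\dot P(f_2)}{\beta\pi^2k^2}+O(k^{-3}).\tag{4}$$

All odd orders vanish when $f_1=f_2=f$, so that

$$\mathrm{cov}\big(f(\mathbf s_0),f(\mathbf s_k)\big)=-\dot P(f)^2\Big[\frac1{\beta\pi^2k^2}+\frac{6\log k}{\beta^2\pi^4k^4}\Big]+\frac{c_f}{k^4}+O\Big(\frac{\log^2k}{k^6}\Big).\tag{5}$$

For $m=1$, reflection symmetry removes the odd orders from Eq. (2) altogether. For $f(s)=s$ one has $\dot P(f)=1$, and the remainder in Eq. (1) is seen to be $-15\log^2k/2\pi^6k^6+O(k^{-6}\log k)$. A bounded function of spacing ratios has $\dot P(f)=0$, so its autocovariance is $O(k^{-4})$.

Summing the expansion with polylogarithms shows that the power spectrum $S_f$ of the sequence $f(\mathbf s_k)$ is smooth on $(0,2\pi)$, and that as $\omega\downarrow0$,

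$$S_f(\omega)=S_f(0)+\dot P(f)^2\Big[\frac{\omega}{\beta\pi}+\frac{\omega^3\log\omega}{\beta^2\pi^3}\Big]+c_f'\omega^2+O(\omega^3).\tag{6}$$

We do not evaluate the lower logarithms, such as $c_f$, and we do not treat three or more blocks.

The idea of the proof is that, at low energies of the Sutherland model, the shift by one level is approximated to any order by a polynomial in the conserved charges. High energies do not contribute at large distances. Together these facts give a recursion in $k$. The charges are Heckman's [15], and generating functions for their eigenvalues appear in [16]. Our high-energy estimate adapts the boost of integrable chains and Mourre's commutator method [17].

***Setting and probabilistic input.***—Put $g=\beta/2$, $p_F=\pi g$ and $\epsilon=\pi/N$. We lift the circular $\beta$ ensemble of $N$ levels to an $N$-periodic configuration on the line. The value $N=\infty$ stands for its local limit $\mathrm{Sine}_\beta$ [1,2].

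A labelled configuration is an increasing sequence $(x_j)_{j\in\mathbb Z}$, with counting function $\mathcal N(x)=\max\{j:x_j\le x\}$. Let $\nu$ be the law of the configuration times the counting measure on its labellings. By Campbell's formula, $\nu$ is also $dx_0$ times the stationary law of the spacings. For finite $N$ its density on $x_1<\dots<x_N<x_1+N$ is proportional to $\prod_{j<l}|\sin\epsilon(x_j-x_l)|^\beta$. We write $\|\cdot\|$ for the norm of $L^2(\nu)$, $T$ for the shift of spacings, and

$$(F,G)=\nu(FG),\qquad G_{\lambda,k}(x)=G\big((x_{j+k}-\lambda)_j\big),\qquad \zeta_k=x_k-x_0-k.$$

We use five facts.

(a) *Rigidity.* For every $p$, uniformly in $N\le\infty$, the $L^p$ norm of $\mathcal N(\lambda)-\mathcal N(0)-\lambda$ is $O(\sqrt{\log(2+|\lambda|)})$. Hence that of $\zeta_k$ is $O(\sqrt{\log(2+|k|)})$.

Indeed, by [1] the count in an arc of angle $\theta$ is within one of $\psi_{N-1}/2\pi$, where $\psi_0=\theta$ and

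$$0\le\psi_{j+1}=\psi_j+\theta+2\,\mathrm{Im}\log\frac{1-\gamma_j}{1-\gamma_je^{i\psi_j}}.$$

The $\gamma_j$ are independent and rotation invariant, with $|\gamma_j|^2\sim\mathrm{Beta}(1,g(j+1))$. The last term is a bounded martingale difference of size at most $C\min(1,\psi_j)|\gamma_j|/(1-|\gamma_j|)$. Since $\psi_j$ has mean $(j+1)\theta$, Burkholder's inequality bounds the squared $L^p$ norm of $\psi_{N-1}-N\theta$ by $C+C\sum_{j\le N}j^{-1}\min(1,j\theta)^{2/p}$.

(b) *Repulsion.* An interval of length $\delta\le1$ contains $n$ or more levels with probability $O(\delta^{gn(n-1)})$.

Let $Z_N=\Gamma(1+gN)/\Gamma(1+g)^N$. By Hölder's inequality, the $n$-point function is at most $(Z_{N-n}/Z_N)\prod_{j<l}|2\epsilon(x_j-x_l)|^\beta$ times the absolute moment of order $n\beta$ of the characteristic polynomial of $N-n$ levels. That moment is $O(N^{gn^2})$ by the Morris integral [18], so the powers of $N$ cancel.

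(c) *The spacings are ergodic.* For finite $N$, minus the logarithm of the density of $s_2,\dots,s_N$ has Hessian at least $\beta\,\mathrm{diag}(s_j^{-2})$. The Brascamp–Lieb inequality [19] gives $\mathrm{var}\sum_{k=1}^Lf(\mathbf s_k)=O(L)$ for every $m$ and $f\in C_c^\infty$. This bound passes to the limit.

(d) *Central limit theorem* [20]. The law of $(\mathcal N(\lambda)-\mathcal N(0)-\lambda)/\sqrt{\log\lambda}$ tends to the centred Gaussian law of variance $\sigma^2$. With the labelling $x_0\le0<x_1$, the spacings have their stationary law weighted by $s_1$. Together with (a), this gives, for even $n$,

$$\langle s_1\zeta_k^n\rangle\sim(n-1)!!\,(\sigma^2\log k)^{n/2}.\tag{7}$$

(e) *Gibbs property* [21]. Given the levels of $\mathrm{Sine}_\beta$ outside a bounded interval $I$ and the number inside, the inner levels have density proportional to $|\Delta(z)|^\beta\prod_iU(z_i)$. Here $\Delta$ is the Vandermonde determinant and $U(z)=\lim_{L\to\infty}\prod_{x_l\notin I,\,|x_l|\le L}|1-z/x_l|^\beta$.

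***Derivation of the first result.***—Steps (i)–(vii) prove the expansion for smooth observables. Steps (viii) and (ix) remove the smoothness.

(i) *Observables.* Use the coordinate $y=\epsilon^{-1}\tan\epsilon x$, which equals $x$ when $N=\infty$. A *kernel* is a smooth function $\Phi$ on $(\mathbb R\cup\{\infty\})^r$, $r\ge0$, that vanishes when any argument is $\infty$. Smoothness and derivative bounds refer to the coordinate $\arctan y$ on the circle $\mathbb R\cup\{\infty\}$. An *observable* is a finite sum of terms

$$\Theta\big(h(u_1),\dots,h(u_4)\big)\sum_{j_1,\dots,j_r}\Phi(y_{j_1},\dots,y_{j_r}),\qquad h(u)=\int_{|x|<N/2}u(y)\,\mathcal N(x)\,dy.\tag{8}$$

Here $u_i\in C_c^\infty(\mathbb R)$ and $\int u_1=1$. The function $\Theta$ is smooth, bounded with all its derivatives, and vanishes when its first argument is large in modulus. Thus only boundedly many labellings of a configuration contribute. Sums run over one period, or are principal values if $N=\infty$. An observable is *local* if its kernels have compact support in $\mathbb R^r$.

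We need uniformity over families of observables depending on a parameter $\varrho\ge2$. A family has *degree* $d\ge1$ if:

- the number of terms is bounded, $\Theta$ ranges over a finite set, and $r\le d$;
- the $u_i$, and the kernels in the local case, are supported in $|y|\le\varrho$;
- for each $p$, the derivatives of order $p$ of $u_i$ and $\Phi$ are $O(\varrho^{d+p})$.

Each operation below turns degree $d$ into degree $O(d)$. We write $O_*(Y)$ for a quantity bounded by $C'\varrho^{Cd}Y$. Both constants may depend on $\beta$ and on the orders of the estimate, but not on $\varrho,N,\lambda,k$. Only $C'$ may depend on the family.

A one-variable kernel is a multiple of $y/(1+y^2)$ plus $O(1/(1+y^2))$. Applying this in each variable bounds the multiple sum in Eq. (8) by $(Cw)^r\|\Phi\|_{C^{2r}}$, where $w=1+|\sum_j(y_j-i)^{-1}|$. By (a) and summation by parts, $w$ is bounded in every $L^p$, and the contribution of $|y_j|>L$ tends to zero in $L^p$ as $L\to\infty$, uniformly in $N$. So observables have $L^p(\nu)$ norms $O_*(1)$, and $\nu(F)$ and $(F,G_{\lambda,k})$ converge as $N\to\infty$.

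At $N=\infty$ we also have, for every $p$,

$$(F,G_{\lambda,k})=O_*\big(\log^p(2+|k|)\,(1+|\lambda-k|)^{-p}\big).\tag{9}$$

To see this, let $u_1,u_1'$ belong to terms of $F,G$. The variable $Y=h(u_1')_{\lambda,k}-h(u_1)-(\lambda-k)$ does not depend on the labelling, and has $L^p$ norms $O_*(\sqrt{\log(2+|\lambda|)})$ by (a). The product of the two terms vanishes unless $Y+\lambda-k$ is bounded. The inequalities of Markov and Hölder give Eq. (9).

(ii) *Conserved charges.* Let $N<\infty$. Observables extend to smooth functions on $\mathbb R^N$ that are symmetric and invariant under $x\mapsto x+N(e_j-e_l)$. They have compact support modulo these symmetries. On equivariant vectors $V=(V_j)$ define

$$(DV)_j=\partial_jV_j+g\sum_{l\ne j}c_{jl}(V_j-V_l),\qquad c_{jl}=\epsilon\cot\epsilon(x_j-x_l).$$

Integration by parts shows that $D$ is skew-symmetric and that the adjoint of the gradient is $\nabla^*V=-\sum_j(DV)_j$. The Sutherland operator and the charges are

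$$\mathcal L=\nabla^*\nabla,\qquad Q_1=\sum_j\partial_j,\qquad Q_n=-\nabla^*D^{n-2}\nabla\quad(n\ge2).\tag{10}$$

Put $z_j=e^{2i\epsilon x_j}$, and let $X$ multiply $V_j$ by $X(x_j)=(z_j-1)/2i\epsilon$.

A *field* $V(y)$ is defined like an observable, with one more argument $y$ of the kernels left free. Its residue $\mathrm{res}\,V=\lim_{y\to\infty}yV(y)$ is an observable. A function is *admissible* if it is a polynomial in $\epsilon$ with observables as coefficients. A vector is admissible if

$$V_j=V^0(y_j)+\epsilon V^1(y_j)+\epsilon H,$$

where $V^0$ is a field, $V^1$ is a polynomial in $\epsilon$ with fields as coefficients, and $H$ is admissible. Then $\sum_jV_j$ is admissible, since $N\epsilon=\pi$.

If $F$ and $V$ are admissible, so are $\nabla F$, $X\nabla F$ and $DV$. This follows from $\partial h(u)/\partial y_j=-u(y_j)$ and

$$\partial_x=(1+\epsilon^2y^2)\partial_y,\qquad X(x)\partial_x=(y+i\epsilon y^2)\partial_y,\qquad c_{jl}=\frac{1+\epsilon^2y_jy_l}{y_j-y_l}.\tag{11}$$

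Indeed, $\partial_y$, $y\partial_y$ and the divided difference map kernels to kernels. The operator $y^2\partial_y$, and $yy'$ times the divided difference, map kernels to smooth functions. These split into kernels once their values at $\infty$ are subtracted. A term independent of $y_l$ gains a factor $N$ when summed over $l$, but it carries $\epsilon^2$.

The same computation gives $\mathrm{res}(DV)^0=-g\sum_jV^0(y_j)$. It also shows that the part $H$ of $DV$ is $-\pi g\,\mathrm{res}\,V^0+O(\epsilon)$, because $yy'[V^0(y)-V^0(y')]/(y-y')$ equals $-\mathrm{res}\,V^0$ at $(\infty,\infty)$. Letting $N\to\infty$ in $\nu(\sum_j(DV)_j)=0$, we get

$$\nu\Big(\sum_j(DV)^0(x_j)\Big)=\pi^2g\,\nu(\mathrm{res}\,V^0).$$

For $V=\nabla F$, both $\mathrm{res}\,V^0$ and $\nu(\sum_jV^0(x_j))$ vanish. By induction, at $N=\infty$,

$$\nu\big(\mathrm{res}(D^n\nabla F)^0\big)=0\qquad(n\ge0).\tag{12}$$

(iii) *Low energies.* Let $\kappa\in\mathbb R^N$ have nonnegative integer differences $\kappa_j-\kappa_{j+1}$. Let $\Psi_\kappa$ be the Jack polynomial, times a real power of $z_1\cdots z_N$, with leading monomial $z^\kappa$. Jack polynomials are triangular in the dominance order, and orthogonal and complete for the circular ensemble [18]. With the Fourier transform in $\sum_jx_j$, the $\Psi_\kappa$ therefore decompose $L^2(\nu)$.

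Expand $c_{jl}=i\epsilon(z_j+z_l)/(z_j-z_l)$ for $|z_1|\gg\dots\gg|z_N|$. The leading term is $i\epsilon\,\mathrm{sgn}(l-j)$, and the others lower exponents. So $Q_n$ is triangular on symmetric monomials. Being symmetric or skew-symmetric, it is diagonal on the $\Psi_\kappa$. Following the coefficient of $z^\kappa$, we find the eigenvalue $i^n\mathbf 1^T\Lambda^n\mathbf 1$, where

$$\Lambda_{jl}=p_j\delta_{jl}-g\epsilon\,\mathrm{sgn}(l-j),\qquad p_j=\bar p_j+2\epsilon\kappa_j,\qquad\bar p_j=g\epsilon(N+1-2j).$$

The matrices $p-\Lambda\pm g\epsilon\mathbf 1\mathbf 1^T$ are triangular. The ratio of their determinants gives

$$\operatorname{artanh}\big[g\epsilon\,\mathbf 1^T(p-\Lambda)^{-1}\mathbf 1\big]=\sum_j\operatorname{artanh}\frac{g\epsilon}{p-p_j}.\tag{13}$$

The eigenvalue of $Q_1$ is $i\xi$, with $\xi=2\epsilon\sum_j\kappa_j$. Put $\tilde\kappa_j=\kappa_j-\kappa_{\lceil N/2\rceil}$ and $\omega=2\epsilon\sum_j\tilde\kappa_j$. The shift $SG=G_{1,1}$ preserves $\sum_{j=1}^Nx_j$, so by homogeneity its eigenvalue is $e^{-i\omega}$. The eigenvalue of $\mathcal L$ is

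$$E=4\epsilon^2\Big[\sum_j\kappa_j^2+g\sum_{j<N}j(N-j)(\kappa_j-\kappa_{j+1})\Big]\ \ge\ 2\epsilon p_F\sum_j|\tilde\kappa_j|\ \ge\ p_F|\omega|,\tag{14}$$

where we used $j(N-j)\ge\frac N2\min(j,N-j)$.

Suppose $E\le1$. Then $\Lambda$ is bounded, $\xi^2\le N$, and $\sum_j|p_j-\bar p_j|=O(1+|\xi|)$. For $\kappa=0$ the left side of Eq. (13) is $\operatorname{artanh}(p_F/p)$. Subtract that case, linearize on a large circle $|p|=\mathrm{const}$, and compare coefficients. With $\phi_n(p)=p^{n-2}(p^2-p_F^2)$, the result for $n\ge2$ is

$$\mathbf 1^T\Lambda^n\mathbf 1=\sum_j[\phi_n(p_j)-\phi_n(\bar p_j)]+O\big((1+\xi^2)/N\big).\tag{15}$$

Given an integer $R\ge1$, take $\phi(p)=p-c\int_0^p(p_F^2-t^2)^Rdt$, with $c$ chosen so that $\phi(\pm p_F)=0$. Write $\phi=\sum_{n\ge3}\alpha_n\phi_n$ and set $Q=\sum_n\alpha_ni^{-n-1}Q_n$. Then

$$Q=-i\omega+O\big(E^{R+1}+(1+\xi^2)/N\big)\qquad\text{on }E\le1.\tag{16}$$

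To check this, insert $p_j=\bar p_j+(\xi-\omega)/N+2\epsilon\tilde\kappa_j$ in $\sum_j[\phi(p_j)-\phi(\bar p_j)]$. The common displacement contributes $O((1+\xi^2)/N)$, because the $\bar p_j$ are equally spaced in $[-p_F,p_F]$ and $\phi'$ has mean zero there. If $\tilde\kappa_j\ne0$, then $\min(j,N+1-j)\le\sum_l|\tilde\kappa_l|$, so $\bar p_j$ is within $O(E)$ of $\pm p_F$. At those two points $\phi'-1$ vanishes to order $R$. The displacements $2\epsilon\tilde\kappa_j$ thus contribute $\omega$, up to the stated error.

(iv) *High energies.* Define $\mathcal K=\sum_j\partial_j^*z_j\partial_j$ and the boost

$$B=\nabla^*X\nabla=(\mathcal K-\mathcal L)/2i\epsilon.$$

The function $\Psi=\sum_jz_j$ satisfies $\mathcal L\Psi=E_1\Psi$. We have $[\mathcal L,[\mathcal L,\Psi]]=16\epsilon^2\mathcal K+E_1^2\Psi$, since both sides are symmetric for $(\cdot,\cdot)$, have the same second-order part, and agree on constants. By the Pieri rule [18], multiplication by $\Psi$, and hence $\mathcal K$, raises one $\kappa_j$ by one. This changes $E$ by $O((1+\sqrt E)/N)$. Moreover, $|(F,\mathcal KG)|\le\|\mathcal L^{1/2}F\|\,\|\mathcal L^{1/2}G\|$.

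Let $\Pi_n$ project on $n-1\le\sqrt E<n$. The function $t\mapsto e^{-it\mathcal L}\mathcal K\Pi_ne^{it\mathcal L}$ has norm $O(n^2)$ and frequencies $O(n/N)$. Bernstein's inequality and summation over $n$ give

$$\big\|(1+\mathcal L)^r(\mathrm{ad}_{\mathcal L}^jB)(1+\mathcal L)^{-r-j-3}\big\|\le C_{r,j}N^{1-j}\qquad(r,j\ge0).\tag{17}$$

Let $\|F\|_{(r)}$ be the largest norm obtained by applying to $F$ a word of length at most $r$ in $B$ and $\mathcal L$. By step (ii), it is $O_*(1)$ for admissible $F$. Uniformly in $N$,

$$\|e^{it\mathcal L}F\|_{(r)}\le C(1+|t|)^{r^2}\|F\|_{(r')},$$

with $r'$ depending on $r$. Indeed, replace each letter $B$ by $e^{-it\mathcal L}Be^{it\mathcal L}$, written as its Taylor polynomial of degree $r-1$ plus a remainder. Products of Taylor polynomials are combinations of words. By Eq. (17), a product containing a remainder gains $N^{1-r}$ from it and loses at most $N^{r-1}$ from the other factors.

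Fix a smooth $\chi$ that vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. For $t\ge1$, let $\psi(E)$ be $\chi(tE)$ or $\chi(tE)/E$. Fourier inversion of $\psi(E)/(1+E)^2$ gives $\|\psi(\mathcal L)F\|_{(r)}\le Ct^{C}\|F\|_{(r'')}$, with $C$ and $r''$ depending on $r$.

Since $X(x+\lambda)=e^{2i\epsilon\lambda}X(x)+X(\lambda)$,

$$X(\lambda)\,(\mathcal LF,G_{\lambda,k})=(BF,G_{\lambda,k})-e^{2i\epsilon\lambda}\big(F,(BG)_{\lambda,k}\big).\tag{18}$$

If $F$ has energies at least $1/2t$, then $F=\mathcal LF'$ with $F'=\chi(4t\mathcal L)\mathcal L^{-1}F$. Equation (18) for $F'$ gains the factor $1/|X(\lambda)|\le\pi/2|\lambda|$ when $|\lambda|\le N/2$. The boost lowers the bottom of the energy support by only $O(1/N)$, so for large $N$ we may repeat this $A$ times. For admissible $F,G$ and $|\lambda|\ge1$, we obtain

$$\limsup_{N\to\infty}\big|(\chi(t\mathcal L)F,G_{\lambda,k})\big|=O_*\big(t^{C_A}|\lambda|^{-A}\big).\tag{19}$$

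The exponent $C_A$ does not depend on $F$ or $G$.

(v) *The recursion.* By Eqs. (14) and (16), the operator $\mathcal R=S-\sum_{a=0}^RQ^a/a!$ is $O(E^{R+1}+(1+\xi^2)/N)$ on $E\le1$. For $|\lambda|\ge2$ and $t\ge2$, split $F$ by means of $\chi(t\mathcal L)$, and apply Eq. (19) to each term of $\mathcal RG$. This gives

$$\limsup_{N\to\infty}|(F,(\mathcal RG)_{\lambda,k})|=O_*\big(t^{C_{A+1}}|\lambda|^{-A-1}+t^{-R-1}\big).$$

With $t=2|\lambda|^{1/C_{A+1}}$ and $R\ge AC_{A+1}$, the right side is $O_*(|\lambda|^{-A})$.

By Eq. (10), $\sum_{a=1}^RQ^aG/a!=\nabla^*W$, where $W$ is a combination of vectors $D^n\nabla G'$ with $G'$ admissible. Let $\sum_{b\ge1}W_by^{-b}$ be the Taylor series of $W^0(y)$ at $\infty$. The $W_b$ are observables that depend on $G$ and $R$ only. By Eq. (12), $\nu(W_1)=0$.

From now on $F$ is local. Moving $\nabla^*$ onto $F$ and letting $N\to\infty$, we find, for $|\lambda|\ge2\varrho$,

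$$(F,G_{\lambda+1,k+1})-(F,G_{\lambda,k})=\sum_{b=1}^{A}\Big(\sum_j\frac{\partial_jF}{(x_j-\lambda)^b},\,(W_b)_{\lambda,k}\Big)+O_*(|\lambda|^{-A}).\tag{20}$$

(vi) *Solving the recursion.* At $N=\infty$ put

$$M_n(F,G;k)=\int(\lambda-k)^n(F,G_{\lambda,k})\,d\lambda,\qquad L_lF=\sum_jx_j^l\,\partial_jF.$$

Each $L_lF$ is local. Translation invariance gives $(L_0F,G_{\lambda,k})=\partial_\lambda(F,G_{\lambda,k})$, so $M_n(L_0F,G)=-nM_{n-1}(F,G)$.

Define $\gamma_{bli}$ by $(x-k-\theta)^{-b}=\sum_{l,i\ge0}\gamma_{bli}\,x^l\theta^ik^{-b-l-i}$. Integrate Eq. (20), taken with accuracy $A+n+2$, against $(\lambda-k)^n$ over $|\lambda-k|\le|k|/4$. Equation (9) controls the omitted range and the Taylor remainders. Hence

$$M_n(F,G;k+1)-M_n(F,G;k)=\sum_{b+l+i\le A}\frac{\gamma_{bli}}{k^{b+l+i}}M_{n+i}(L_lF,W_b;k)+O_*(|k|^{-A-1/2}).\tag{21}$$

For $2\le|k|\le4\varrho$ this holds trivially by Eq. (9). We claim that for $k\ge2$,

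$$M_n(F,G;k)=\sum_{0\le a<A}k^{-a}q_{n,a}(F,G;\log k)+O_*(k^{-A+1/2}),\tag{22}$$

where the $q_{n,a}$ are polynomials of bounded degree with coefficients $O_*(1)$.

For $A=0$ this follows from Eq. (9). Assume it for $A-1$ and all $n$, and, if $n\ge1$, for $A$ and $n-1$. The only term of Eq. (21) with the prefactor $k^{-1}$ is $nk^{-1}M_{n-1}(F,W_1)$, and all others carry at least $k^{-2}$. So the right side has an expansion with the summable error $O_*(k^{-A-1/2})$. Euler–Maclaurin summation gives Eq. (22).

(vii) *Powers of the logarithm.* Fix $F$ and $G$. For a configuration with $x_0=0$, let $F^{(a)}=\int u^aF(x+u)\,du$. The argument for Eq. (9) shows that $\nu(|F|^p|x_0|^{p'})<\infty$ for all $p,p'\ge1$, so $F^{(a)}$ has all moments. By (a),

$$M_n(F,G;k)=\big\langle F^{(0)}\,(G^{(0)}\!\circ T^k)\,\zeta_k^n\big\rangle+O(\log^{(n-1)/2}k).$$

Thus $\deg q_{n,0}\le n/2$, and $M_n/\log^{n/2}k$ has a limit. A fixed shift of $F^{(0)}$ or of $G^{(0)}$ leaves the limit unchanged, because it alters $\zeta_k$ by $O(1)$ in every $L^p$. We may therefore replace both factors by ergodic averages and, by (c), by their means. The same applies to $s_1$ in Eq. (7). For even $n$, with $(-1)!!=1$, this gives

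$$q_{n,0}(F,G;L)=(n-1)!!\,\sigma^n\,\nu(F)\nu(G)\,L^{n/2}+\text{lower powers}.\tag{23}$$

Give the monomial $k^{-a}\log^ck$ in $M_n$ the *weight* $n+a-2c$. We show by induction on $n+a$ that all monomials with $a\ge1$ have weight at least two.

Compare coefficients of $k^{-a-1}$ in Eq. (21), after eliminating $L_0$. On the left we get $q'_{n,a}-aq_{n,a}$, which has the degree of $q_{n,a}$, plus terms coming from $q_{n,a'}$ with $a'<a$. These terms have weight at least three, since for $a'=0$ a logarithm is lost.

On the right, the term $(b,l,i)$ involves only smaller values of $n+a$, and raises the weight by $\max(l,1)+b-1$. This is at least two unless $b=1$, when it is at least one. For $b=1$ there is no monomial of weight zero to start from, by Eq. (23) and $\nu(W_1)=0$. This completes the induction.

For $n=0$ we conclude that $q_{0,0}=\nu(F)\nu(G)$, $q_{0,1}=0$, and $\deg q_{0,a}\le a/2-1$ for $a\ge2$.

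(viii) *Smoothing.* Fix a large integer $n\ge m$, let $\delta$ be small, and put $\varrho=\delta^{-7}$. For measurable $f$ with $|f|\le1$, let

$$\hat f=\mathbb 1\{0\le x_0\le1,\ x_m\le1/\delta\}\,f(\mathbf s_0).$$

We construct $O(\varrho^{Cn})$ uniformly bounded local observables $F_\alpha$ of degree $O(n)$, and signed measures $\tau_\alpha$ of bounded mass on $(0,1/\delta]^m$, such that

$$\tilde f=\sum_\alpha\tau_\alpha(f)F_\alpha\quad\text{satisfies}\quad\nu(\hat f-\tilde f)=O(\varrho^{-c_0n^2}),\qquad c_0=g/20.\tag{24}$$

The bound also holds if $f$ depends on the restriction of $\mathcal N$ to $|x|>\varrho$.

We first isolate the block between two gaps. Take $\eta\in C_c^\infty(-\frac12,\frac12)$ with values in $[0,1]$ and $\eta=1$ on $[-\frac14,\frac14]$. For $v\in\delta\mathbb Z$ put $e_v=\eta\big(\sum_j\eta((x_j-v)/\delta)\big)$. This equals one if the cell of length $\delta$ centred at $v$ is empty, and zero if a level lies within $\delta/4$ of $v$.

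Number the cells outwards from the one containing $x_m$, and insert

$$1=\sum_{i=1}^ne_{(i)}\prod_{l=1}^{i-1}(1-e_{(l)})+\prod_{l=1}^n(1-e_{(l)}).$$

Do the same to the left of $x_0$. By (b), the event that some interval of length $(n+1)\delta$ in $[-1,2/\delta]$ contains $n$ levels has probability $O(\delta^{gn(n-1)-2})$. By Cauchy–Schwarz, its contribution is within the error of Eq. (24).

Up to this error, $\hat f$ is a sum of $O(\delta^{-4})$ terms $e_ve_{v'}\mathbb 1_{I,J}\,\varphi(x_J)$. Here $\mathbb 1_{I,J}$ indicates that the levels in $I=(v,v')$ have the label set $J$, with $r=|J|\le3n$. The function $\varphi$ on $\mathbb R^r$ is $f$ times a fixed function with values in $[0,1]$, extended by zero to unordered arguments. The factor $e_ve_{v'}\mathbb 1_{I,J}$ has the form $\Theta$ of Eq. (8). Indeed, on the support of $e_ve_{v'}$, the integers $\mathcal N(v)$ and $\mathcal N(v')$ equal $h(u)$ for bumps $u$ of width $\delta/4$.

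Next we smooth $\varphi$. Cover $[v+\delta/4,v'-\delta/4]^r$ by a grid of cubes $\square$ of side $\delta^5$. Let $\psi_\square\ge0$ be a rescaled bump, equal to one on $\square$ and supported in the tripled cube. Define a polynomial $\pi_\square$ of degree at most $d'$ by

$$\int\psi_\square\pi_\square\,q\,|\Delta|^\beta=\int_\square\varphi\,q\,|\Delta|^\beta\qquad\text{for all polynomials }q\text{ of degree}\le d'.$$

Rescale $\square$ to the unit cube and normalize $\Delta$ in the finite-dimensional space of polynomials containing it. The Gram matrices then lie in a compact set of positive definite matrices. So the coefficients of $\pi_\square$ in the rescaled variables have the form $\tau_\alpha(f)$, with $\tau_\alpha$ of bounded mass.

Replace $\varphi(x_J)$ by $\sum_\square\psi_\square\pi_\square$, summed over distinct $r$-tuples of levels. By inclusion–exclusion, each monomial of each $\pi_\square$ yields an observable $F_\alpha$ as required.

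To bound the error, condition on $\mathcal N$ outside $I$ and use (e). Let $w'$ be $w$ computed from the outer levels. The event $w'>1/\delta$ has probability smaller than any power of $\delta$. If $z\in I$ is at distance at least $\delta/8$ from the endpoints, every outer level satisfies $|x_l-i|\le C\delta^{-2}|x_l-z|$. Hence, when $w'\le1/\delta$, the derivatives of order $p\ge1$ of $\log U$ at $z$ are $O(\delta^{-4p})$.

On each tripled cube, $e_ve_{v'}\prod_iU(z_i)$ is therefore a polynomial of degree $d'$, up to $O(\delta^{d'+1})\prod_iU(z_i)$. By the choice of $\pi_\square$, the conditional expectation changes by $O(\delta^{d'+1})$. Taking $d'$ large proves Eq. (24).

(ix) *Conclusion.* For a function $H$ of two blocks,

$$P_k(H)=\int d\lambda\ \nu\big(\mathbb 1_{[0,1]}(x_0)\,\mathbb 1_{[0,1]}(x_k-\lambda)\,H(\mathbf s_0,\mathbf s_k)\big).$$

Fix $A$ and $p$. Let $K=\varrho^{C_1n}$, with $C_1=C_1(A)$ so large that the losses $\varrho^{Cn}$ below amount to at most $K^{1/4}$. Then take $n\ge p$ so large that $\varrho^{-c_0n^2}\le K^{-A-2}$.

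Let $K\le k\le4K$. By (a), we may restrict $\lambda$ to $[k/2,2k]$ and truncate both blocks as in $\hat f$. Apply Eq. (24) to each block in turn, and restore the range of $\lambda$ by Eq. (9). In the norm $\|\cdot\|_{[p]}$, this gives

$$P_k=\sum_{\alpha,\alpha'}M_0(F_\alpha,F_{\alpha'};k)\,\tau_\alpha\otimes\tau_{\alpha'}+O(K^{-A})=\sum_{a<A,\,b}\mu^K_{a,b}\frac{\log^bk}{k^a}+O(K^{-A+3/4}).\tag{25}$$

Only the monomials allowed by step (vii) occur.

The expansions for $K$ and $2K$ both hold on $[2K,4K]$. Since the functions $u^{-a}\log^bu$ are linearly independent on $[2,4]$,

$$\|\mu^K_{a,b}-\mu^{2K}_{a,b}\|_{[p]}=O(K^{a-A+3/4}\log^AK).$$

So the coefficients converge along powers of two, and Eq. (25) holds with the limits $\mu_{a,b}$ and an error $o(k^{1-A})$. By Eq. (24), $\mu_{0,0}=P\otimes P$. Asymptotic expansions are unique, so the limits do not depend on $A$ or $p$. Using $A+1$ in place of $A$ gives Eq. (2). ∎

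***Derivation of the second result.***—(i) *Leading logarithms.* The monomial $k^{-2j}\log^{j-1}k$ of $M_0(F,G)$ has weight two. By step (vii), it arises only from the terms of Eq. (21) with $l\le1$ and $b\le2$. Put $\dot F=F+L_1F$. After integration by parts in $\lambda$, these terms are the expansion of $-\lambda^{-2}(\dot F,(W_1)_{\lambda,k})+2\lambda^{-3}(\dot F,(W_2)_{\lambda,k})$ about $\lambda=k$. Their sum is

$$\sum_{i\ge0}(-1)^i(i+1)\Big[-\frac{M_i(\dot F,W_1)}{k^{i+2}}+(i+2)\frac{M_i(\dot F,W_2)}{k^{i+3}}\Big].$$

We need the monomial of weight one in $M_{2j-1}(\dot F,W_1)$ and that of weight zero in $M_{2j-2}(\dot F,W_2)$. The second is given by Eq. (23). So is the first, because the terms of order $k^{-1}$ in Eq. (21) yield

$$2j\,q_{2j-1,0}(\dot F,W_1)=q'_{2j,0}(\dot F,G).$$

Summation over $k$ divides by $-2j$. The coefficient of $k^{-2j}\log^{j-1}k$ in $M_0(F,G)$ is therefore

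$$-(2j-1)!!\,\sigma^{2j-2}\,\nu(\dot F)\,\big[\tfrac12\sigma^2\nu(G)+\nu(W_2)\big].\tag{26}$$

The reflection $x_j\mapsto-x_{-j}$ preserves $\nu$, locality and $\nu(\dot F)$, and exchanges the roles of $F$ and $G$. Hence, for local $G$, the bracket in Eq. (26) may be replaced by $\Gamma\,\nu(\dot G)$, with a constant $\Gamma$ depending only on $\beta$.

Let $f\in C_c^\infty((0,\infty)^m)$. Step (viii) applies uniformly to the process dilated by $t\in[\frac12,2]$, since (b), (e) and the moment bounds on $w$ remain valid. Thus

$$t\,\nu(\tilde f(t\,\cdot))=\langle f(t\mathbf s_0)\rangle+O(\varrho^{-c_0n^2}).$$

The second derivative of the left side in $t$ is $O(\varrho^{Cn})$. By interpolation, its first derivative at $t=1$, which is $\nu(\tilde f+L_1\tilde f)$, tends to $\dot P(f)$ if $n$ is large. Passing to the limit in Eq. (25),

$$\mu_{2j,j-1}=-(2j-1)!!\,\sigma^{2j-2}\,\Gamma\,\dot P\otimes\dot P.$$

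The second difference of $\langle\zeta_k^2\rangle$ is $2\delta I_k$, and $\langle\zeta_k^2\rangle\sim\sigma^2\log k$ by step (vii). With Eq. (2), this forces $\mu_{2,0}(s_1\otimes s_1)=-\sigma^2/2$. So $\mu_{2,0}\ne0$, and $\dot P$ is a signed measure with finite moments. Smooth truncation on a logarithmic scale gives $\dot P(s_1)=\langle s_1\rangle=1$. Hence $\Gamma=\sigma^2/2$, which proves the first formula of Eq. (3).

(ii) *Parity.* Equation (21) holds for both signs of $k$. As $k\to-\infty$, it gives an expansion in $k^{-a}\log^b|k|$ whose polynomials obey the same relations. These relations determine all $q_{n,a}$ from the $q_{n,0}$, as in step (vii).

Since $M_0(F,G;-k)=M_0(G,F;k)$, the second formula of Eq. (3) follows once the two expansions agree at order zero. By Eq. (9), it suffices to prove, for fixed $F,G$ and integer $K\to\infty$, that

$$(F,G_{K+\theta,K})-(F,G_{-K+\theta,-K})=O\big((1+|\theta|)K^{-1/4}\big).\tag{27}$$

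We pass from $K$ to $-K$ by a rotation through imaginary time, working at finite $N$.

Let $\mathcal H$ be the Hessian of minus the logarithm of the density. Then $\nabla\mathcal L=(\mathcal L+\mathcal H)\nabla$, so $[\mathcal L,B]=\nabla^*[\mathcal L+\mathcal H,X]\nabla$. The identity $\epsilon^2(X(x_j)-X(x_l))/\sin^2\epsilon(x_j-x_l)=z_j(c_{jl}-i\epsilon)$ gives

$$\big([\mathcal L+\mathcal H,X]V\big)_j=-z_j\Big[2(DV)_j+2i\epsilon V_j+i\epsilon\beta\sum_{l\ne j}V_l\Big].$$

Take $V=\nabla G$. As $DV$ is admissible and $|z_j-1|\le2\min(1,\epsilon|y_j|)$, each component differs from $-2(DV)_j$ by $O(w^C/N)$. Hence

$$[\mathcal L,B]G=2Q_3G+\nabla^*V',\qquad\|V'\|=O(N^{-1/2}).\tag{28}$$

Regard $\omega$ and $\xi$ as operators. For real $k$ and $t\ge0$, put

$$\Xi(k,t)=\big(F,e^{-t\mathcal L-ik\omega-i\theta\xi}G\big).$$

For integer $k$, $\Xi(k,0)=(F,G_{k+\theta,k})$. By Eq. (14), the derivatives of $\Xi$ of order $j$ are $O((1+t)^{-j})$.

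Apply Eq. (18), with $\lambda=k+\theta$, to $F$ and $e^{-t\mathcal L}G$. We use three facts:

- By Eq. (17), $Be^{-t\mathcal L}G=e^{-t\mathcal L}(B+t[\mathcal L,B])G+O(t^2/N)$.
- The terms containing $BF$ or $BG$ are $O((1+t)^{-1/2})$, because these functions are divergences of vectors bounded in $L^2$.
- By Eq. (16) with $R=1$, $Q_3=-2ip_F^2\omega+O(E^2+(1+\xi^2)/N)$ on $E\le1$. Higher energies are damped by $e^{-t}$.

Together with Eq. (28), they give, for integer $k$,

$$4p_F^2\,t\,\partial_k\Xi-k\,\partial_t\Xi=O\big((1+|\theta|)(1+t)^{-1/2}\big)+o(1),\tag{29}$$

where $o(1)$ refers to $N\to\infty$ with $k,t$ bounded. For other real $k$, the derivative bounds add an error $O((1+|k|+t)/(1+t)^2)$.

Put $t_0=K^{3/4}$. Between $(\pm K,0)$ and $(\pm K,t_0)$, Eq. (29) shows that $\Xi$ changes by $O((1+|\theta|)t_0/K)$. Join $(K,t_0)$ to $(-K,t_0)$ along the upper arc of the ellipse $k^2+4p_F^2t^2=\mathrm{const}$. The left side of Eq. (29) is a constant multiple of the angular derivative on this arc. The change along it is thus $O((1+|\theta|)t_0^{-1/2}+K/t_0^2)$. Letting $N\to\infty$ gives Eq. (27) and completes the proof of Eq. (3). ∎
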